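\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\MM}{\mathbb M}
\newcommand{\FF}{\mathbb F}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\title[Compressibility and free independence]{Compressibility and free independence for AFD subalgebras of II$_1$ factors}
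\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Popa proved that if $Q\subset M$ is compressible, then ${}_NL^2M_Q$ has a non-zero coarse part for every AFD subalgebra $N\subset M$. We obtain infinitely many copies of the whole coarse bimodule under a strictly weaker hypothesis. For separable II$_1$ factors this hypothesis is also necessary, once $M$ is stabilized by $\cB(\ell^2\mathbb N)$. If $M=Q*Q_0$ with $Q,Q_0$ diffuse, separable and Connes embeddable, we show that some unitary conjugate of $N$ is in fact free independent to $Q$. The same holds for any two amenable subalgebras of a free group factor. This proves Popa's weak free complementation conjecture and his compressibility conjecture. We prove his strengthened weak free complementation conjecture as well.
\end{abstract}

\maketitle

\section{Introduction}

We study in this paper the position of an approximately finite dimensional (AFD) subalgebra $N$ of a tracial W$^*$-algebra $(M,\tau)$ relative to a second subalgebra $Q$. Following [P25], $Q\subset M$ is \emph{compressible} if there are averaging maps $\Phi=\frac1n\sum_{i=1}^n\Ad(u_i)$, $u_i\in\cU(M)$, with $\|(\Phi-\tau)_{|Q}\|_{cb}$ arbitrarily small. This happens as soon as some diffuse subalgebra of $M$ is free independent to $Q$ (1.4 in [P25]). The main theorem of [P25] shows that if $Q$ is compressible and $N$ is AFD, then ${}_NL^2M_Q$ has a non-zero \emph{coarse part}, that is, a non-zero sub-bimodule contained in a multiple of $L^2N\vt L^2Q$.

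Our first result finds the exact hypothesis behind this theorem and sharpens its conclusion. Call \emph{elementary} a map of the form $\Theta(y)=\sum_{i=1}^na_i^*ya_i$, where $a_i\in M$ and $\sum_ia_i^*a_i=1$. We say that $Q\subset M$ is \emph{cp-compressible} if there are elementary maps with $\|(\Theta-\tau)_{|Q}\|_{cb}$ arbitrarily small. This is strictly weaker than compressibility, even for subfactors (Example \ref{ex}).

\begin{theorem}\label{A}
Let $Q\subset M$ be a tracial W$^*$-inclusion with $Q$ diffuse, and consider the following conditions.

$(a)$ $Q\subset M$ is cp-compressible.

$(b)$ If $\cN$ is a $\sigma$-finite W$^*$-algebra and ${}_\cN\cH_M$ is a weakly coarse bimodule on which $\cN$ acts faithfully, then ${}_\cN\cH_Q$ contains $(L^2\cN\vt L^2Q)^{\oplus\infty}$.

$(c)$ For every AFD subalgebra $\cN\subset M\vt\cB(\ell^2\mathbb N)$, the $\cN-Q$ bimodule $L^2M\vt\ell^2\mathbb N$ contains $L^2\cN\vt L^2Q$.

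Then $(a)\Rightarrow(b)\Rightarrow(c)$. In particular, $(a)$ implies $(L^2N\vt L^2Q)^{\oplus\infty}\subset{}_NL^2M_Q$ for every AFD subalgebra $N\subset M$. If $M$ is a separable {\rm II}$_1$ factor, the three conditions are equivalent. If moreover $Q'\cap M=\mathbb C$, they are equivalent to compressibility.
\end{theorem}

A copy of the coarse bimodule amounts to a vector $\xi$ with $\langle x\xi y,\xi\rangle=\tau(x)\tau(y)$ for $x\in N$, $y\in Q$. One would like much more, namely a unitary that puts $N$ in free position with respect to $Q$. Our main result provides one for free products, the basic examples of [P25], under an embeddability assumption.

\begin{theorem}\label{B}
Let $M=Q*Q_0$, where $Q,Q_0$ are diffuse, separable, Connes embeddable tracial W$^*$-algebras. Given any AFD subalgebra $N\subset M$, there exists $u\in\cU(M)$ such that $uNu^*$ is free independent to $Q$. In particular, every AFD subalgebra of $M$ is compressible.
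\end{theorem}

In a free group factor, $Q$ can also be an arbitrary amenable subalgebra. As in [P25], we write $F_0(Q)$ for the set of self-adjoint unitaries of trace $0$ in $M$ that are free independent to $Q$.

\begin{theorem}\label{C}
Let $M=L\FF_t$, $1<t\le\infty$, and let $Q\subset M$ be an amenable W$^*$-subalgebra.

$1^\circ$ There is a copy of $L\FF_\infty$ in $M$ that is free independent to $Q$, so $Q\subset M$ is compressible. Also, every amenable $N\subset M$ has a unitary conjugate that is free independent to $Q$.

$2^\circ$ If $Q$ is maximal amenable, then $F_0(Q)$ spans a weakly dense subspace of $M\ominus Q$.
\end{theorem}

Part $1^\circ$ proves the weak free complementation (wFC) conjecture and the compressibility conjecture, and part $2^\circ$ proves the strengthened wFC conjecture (respectively 3.2.1, 3.2.3 and 3.2.2 in [P25]). To our knowledge, the wFC property had only been verified for particular subalgebras. Boschert, Davis and Hiatt treated free reassemblies of the generator MASAs, the radial MASA and other concrete examples in [BDH24], and Shlyakhtenko showed in [Sh26a] that the commutator MASA of $L\FF_2$ is freely complemented. General free independence results were available in ultrapowers ([P95], [HI24], [JK24]), but these do not produce elements of $M$ itself.

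To get exact freeness inside $M$, we take a free Brownian motion $S$ among the generators of $M$ and enlarge its filtration by a conjugate of $N$. We show that this conjugate can be read off from noisy observations of finite total energy. A volume argument in matrix algebras then bounds the drift that $S$ acquires in the larger filtration. Removing the drift leaves a free Brownian motion which is free from the initial algebra. The model for this is the classical relation between enlargement of filtrations and mutual information (see [ADI06]). In free probability, the closest ideas we know are in the work of Biane, Capitaine and Guionnet on matrix Brownian motion [BCG03] and of Dabrowski on time reversal [D14].

We carry out these proofs for factors of the form $P*L\FF_\infty$. The passage to $L\FF_t$ with $t<\infty$ and to $Q*Q_0$ uses OpenAI's recent isomorphism theorem for free group factors [O26] and Shlyakhtenko's absorption theorem [Sh26b]. These two preprints are used nowhere else. Theorem \ref{C}.$2^\circ$ also uses the solution of the Peterson--Thom conjecture.

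Theorem \ref{A} is proved in Section 1. Section 2 contains the construction of the free Brownian motion, which is applied in Section 3 to prove Theorems \ref{B} and \ref{C}. Section 4 gives an application to ergodic inclusions and lists what remains open.

\section{Compressibility and coarse bimodules}

Subalgebras are unital, and a W$^*$-algebra is called separable if its predual is. We use freely the equivalence of amenability, injectivity and approximate finite dimensionality [C76]. A bimodule ${}_\cN\cH_M$ is \emph{weakly coarse} if it defines a representation of $\cN\otimes_{\min}M^{op}$. This is automatic when $\cN$ is AFD [EL77], which gives $(b)\Rightarrow(c)$ in Theorem \ref{A}.

Both compressibility properties pass to opposite algebras. So in this section we drop the symbol $op$ and view $\cN$ and $M$ as acting on the left, with commuting actions. We denote by $\cH^{co}$ the largest subspace invariant under $\cN$ and $Q$ on which their joint action extends normally to $\cN\vt Q$.

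\begin{proposition}\label{forward}
Let $Q\subset M$ be cp-compressible and let $\cN,\cH$ be as in {\rm\ref{A}}$(b)$. Then $\cP=\cN\vt Q$ acts faithfully on $\cH^{co}$. If $Q$ is diffuse, then $\cH^{co}$ contains $(L^2\cP)^{\oplus\infty}$.
\end{proposition}

\begin{proof}
Let $\pi$ be the representation of $\cN\otimes_{\min}M$ on $\cH$. Fix $0<\eps<1$ and an elementary map $\Theta=\sum_{i=1}^na_i^*\cdot a_i$ with $\|(\Theta-\tau)_{|Q}\|_{cb}\le\eps^2$. The unital completely positive (ucp) maps $\pi\circ(\id\otimes\Theta)$ and $\pi\circ(\id\otimes\tau)$ on $\cN\otimes_{\min}Q$ are at cb-distance at most $\eps^2$. They are dilated by the isometries
$$
V_1:\cH\to\cH^{\oplus n},\quad V_1\xi=(a_i\xi)_i,\qquad\qquad V_2:\cH\to\cH\vt L^2Q,\quad V_2\xi=\xi\otimes\hat1 .
$$
By (Theorem 1 in [KSW08]), two ucp maps into $\cB(\cH)$ at cb-distance at most $\eps^2$ have Stinespring isometries at distance at most $\eps$ in a common representation. By uniqueness of minimal dilations, there is thus a contraction $W:\cH\vt L^2Q\to\cH^{\oplus n}$ that intertwines the actions of $\cN\otimes_{\min}Q$ and satisfies $\|WV_2-V_1\|\le\eps$.

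Let $e\in\cN'\vt Q'$ be the right support of $W$. Then $V_2^*eV_2\ge(1-\eps)^2$, and the polar decomposition of $W$ embeds the $\cP$-module $e(\cH\vt L^2Q)$ in $(\cH^{co})^{\oplus n}$. If $z$ is a central projection of $\cP$ and $v\in\cN'$ is an isometry, then
\begin{equation}\label{central}
(\id\otimes\tau)(z)=v^*V_2^*zV_2v\le V_2^*(v\otimes1)^*ze(v\otimes1)V_2+2\eps .
\end{equation}
If $z\cH^{co}=0$, then $ze=0$, so $(\id\otimes\tau)(z)\le2\eps$ for every $\eps$, and $z=0$. This proves faithfulness (compare 2.5 in [P25]).

Assume from now on that $Q$ is diffuse. Then $M$ has no injective direct summand $Mp\neq0$. Otherwise the first part would apply to $L^2(Mp)$, with $\cN$ the full commutant of $M$. The invariant subspaces are then the spaces $qL^2(Mp)$ with $q\in Q'\cap Mp$ a projection, and each contains the $Q$-central vector $\hat q$. A coarse bimodule over a diffuse algebra has no non-zero central vector, so the coarse part would be $0$, a contradiction.

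Returning to the given $\cH$, we deduce that $\cN'$ is properly infinite. Indeed, by Arveson's theorem $\pi$ extends to a ucp map on $\cN\otimes_{\min}\cB(L^2M)$. Since $\cN$ lies in its multiplicative domain, this map sends $1\otimes\cB(L^2M)$ into $\cN'$. If $\cN'p$ were finite for a central projection $p\ne0$, we could cut by $p$ and compose with a conditional expectation onto $\pi(M)p$. This would make a direct summand of $M$ injective.

So there are isometries $v_1,v_2,\dots\in\cN'$ with orthogonal ranges. Suppose the commutant of $\cP$ on $z\cH^{co}$ is finite. Then $ze$ is a finite projection of $\cN'\vt Q'$. As the center is $\sigma$-finite, the summand under the central support of $ze$ has a faithful normal semifinite trace with $\Tr(ze)<\infty$. The positive contractions $f_j=(v_j\otimes1)^*ze(v_j\otimes1)$ satisfy $\sum_j\Tr(f_j)\le\Tr(ze)$, so they tend weakly to $0$. Again \eqref{central} gives $(\id\otimes\tau)(z)\le2\eps$ for every $\eps$, and $z=0$.

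Thus $\cH^{co}$ is a faithful normal $\cP$-module with properly infinite commutant. Since $\cP$ is $\sigma$-finite, it contains $(L^2\cP)^{\oplus\infty}$.
\end{proof}

For the converse, let $\cX_k$ be the set of self-adjoint contractions $x\in Q\otimes\MM_k$ with $(\tau\otimes\id)(x)=0$, where $\MM_k=\MM_k(\mathbb C)$. Their union $\cX$ is closed under direct sums and under $x\mapsto-x$. We apply maps on $M$ entrywise to matrices, and for an elementary map we put $|\Theta|_Q=\sup_{x\in\cX}\|\Theta(x)\|$. The cb-norm of a $^*$-preserving map can be computed on self-adjoint matrices, so
$$
|\Theta|_Q\le\|(\Theta-\tau)_{|Q}\|_{cb}\le2|\Theta|_Q .
$$

\begin{lemma}\label{duality}
Let $M$ be a {\rm II}$_1$ factor, $\omega$ a normal state on $\tilde M=M\otimes\MM_r$, and $c>0$. View $Q$ as $Q\otimes1\subset\tilde M$. Assume $\theta(x)\le c$ for all $k$, all $x\in\cX_k$ and all states $\theta$ on $\tilde M\otimes\MM_k$ that extend $\omega$. Then $|\Theta|_Q\le3c$ for some elementary map $\Theta$ on $M$.
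\end{lemma}

\begin{proof}
The function $x\mapsto\inf\{\omega(b)\mid b=b^*\in\tilde M,\ x\le b\otimes1\}$ is sublinear on the self-adjoint part of $\tilde M\otimes\MM_k$, and any linear functional below it is a state extending $\omega$. By Hahn--Banach, it is at most $c$ on $\cX_k$. Taking direct sums, for each finite set $F\subset\cX$ containing $0$ we get $b_F\ge0$ with $\omega(b_F)\le2c$ and $x\le b_F\otimes1$ for all $x\in F$.

Write $\omega=\tau(d\,\cdot)$ with $d\in L^1\tilde M_+$. Take a weak$^*$ cluster point in $\tilde M^*$ of the net $\tau(d^{1/2}b_Fd^{1/2}\,\cdot)$, and let $e\in L^1\tilde M_+$ be the density of its normal part. Taking normal parts preserves order, so
$$
\tau(e)\le2c,\qquad d^{1/2}xd^{1/2}\le e\otimes1,\quad\forall x\in\cX .
$$
Since $\tau(3cd-e)\ge c$, the spectral projection $q$ of $3cd-e$ for $[c/2,\infty)$ is non-zero. We have $qdq\ge q/6$ and $qeq\le3c\,qdq$. Hence $v=d^{1/2}q(qdq)^{-1/2}$ satisfies $v^*v=q$ and $\pm v^*xv\le3cq\otimes1$ for $x\in\cX$.

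Choose partial isometries $w_1,\dots,w_n\in\tilde M$ with $w_iw_i^*\le q$ and $\sum_iw_i^*w_i=1$. Define $\Theta(y)$ as the $(1,1)$ entry of $\sum_iw_i^*v^*(y\otimes1)vw_i\in M\otimes\MM_r$. This map is elementary and $|\Theta|_Q\le3c$.
\end{proof}

\begin{proposition}
If $M$ is a separable {\rm II}$_1$ factor, then $(c)\Rightarrow(a)$ in Theorem {\rm\ref{A}}.
\end{proposition}

\begin{proof}
If $(a)$ fails, there is $c>0$ with $|\Theta|_Q>3c$ for all elementary $\Theta$. Let $\{\xi_j\}_j$ be a dense sequence in the unit sphere of $\cH=L^2M\vt\ell^2\mathbb N$. We construct recursively commuting matrix subfactors $D_j\subset M'$ and self-adjoint contractions $x_j\in Q\otimes D_j$ with
$$
(\tau\otimes\id)(x_j)=0,\qquad\langle x_j\xi_j,\xi_j\rangle>c .
$$
At step $j$, let $\omega$ be the vector state of $\xi_j$ on $\tilde M=M\vee D_1\vee\dots\vee D_{j-1}$. Lemma \ref{duality} gives $k$, $x\in\cX_k$ and an extension $\theta$ of $\omega$ to $\tilde M\otimes\MM_k$ with $\theta(x)>c$. The state $\theta$ is normal because $\omega$ is. So it is given by a vector $\eta$ in a separable $\tilde M\otimes\MM_k$-module $\mathcal K$, which we may take of infinite dimension over $\tilde M$. The cyclic $\tilde M$-modules generated by $\eta$ and $\xi_j$ are isomorphic and have dimension at most $1$, so both have complements of infinite dimension. Thus there is an $\tilde M$-linear unitary $\mathcal K\to\cH$ taking $\eta$ to $\xi_j$. It carries $\MM_k$ and $x$ to the required $D_j$ and $x_j$.

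The algebra $\cN=\bigvee_jD_j$ is AFD. If $\cH$ contained $L^2\cN\vt L^2Q$, a unit vector $\xi=\zeta\otimes\hat1$ would satisfy $\langle x_j\xi,\xi\rangle=0$ for all $j$. This is impossible when $\|\xi-\xi_j\|<c/2$.
\end{proof}

The next result completes the proof of Theorem \ref{A}. It uses the observation, due to K\"ummerer and Maassen for matrix algebras [KM87], that symmetric Lindblad generators are tangent to averages of inner automorphisms.

\begin{proposition}
If $Q'\cap M=\mathbb C$ and $Q\subset M$ is cp-compressible, then it is compressible.
\end{proposition}

\begin{proof}
Let $0<\eps<1$, take $\Theta=\sum_ia_i^*\cdot a_i$ with $|\Theta|_Q\le\eps$, and put $d=\sum_ia_ia_i^*$. Precomposing $\Theta$ with an average over unitaries of $Q$ does not increase $|\Theta|_Q$, and replaces $d$ by an average of its $\cU(Q)$-conjugates. As $\tau(d)=1$ and $Q'\cap M=\mathbb C$, we may assume $\|d-1\|_2<\eps$.

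Let $\Psi(y)=\sum_ja_j\Theta(y)a_j^*$, so that $\pm\Psi(x)\le\eps d$ for $x\in\cX$. The family $(a_ia_j^*)_{i,j}$ is closed under adjoints. So if $h_1,\dots,h_m$ are the real and imaginary parts of its members, then $\Psi(y)=\sum_lh_lyh_l$ and $\sum_lh_l^2=d$. Put
$$
L(y)=\Psi(y)-\tfrac12(dy+yd),\qquad\Phi_s=\frac1{2m}\sum_l\big(\Ad(e^{ish_l})+\Ad(e^{-ish_l})\big).
$$
Then $ms^{-2}(\Phi_s-\id)\to L$ in cb-norm as $s\to0$. Hence, for small $s$, a long Ces\`aro mean $\Phi$ of the powers of $\Phi_s$ satisfies $\|\Phi\circ L\|_{cb}\le\eps$. Following $\Phi$ by a further averaging map, Dixmier's theorem lets us assume also that $\|\Phi((d-1)^2)\|\le\eps^2$. By Cauchy--Schwarz, $\|\Phi((d-1)x)\|\le\eps$ for any contractive matrix $x$ over $M$. For $x\in\cX$, the identity
$$
x=\Psi(x)-L(x)-\tfrac12\big((d-1)x+x(d-1)\big)
$$
now gives $\|\Phi(x)\|\le\eps(1+\eps)+2\eps\le4\eps$.
\end{proof}

\begin{example}\label{ex}
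Let $P=L\FF_\infty$ and let $\sigma:P\to P$ be the one-sided shift of the generators. Put $Q=\{\mathrm{diag}(y,\sigma(y))\mid y\in P\}\subset M=\MM_2(P)$. The elementary map $\sum_ie_{i2}\cdot e_{2i}$ sends $\mathrm{diag}(y,\sigma(y))$ to $\mathrm{diag}(\sigma(y),\sigma(y))$, and $\sigma(P)\subset P$ is compressible. So $Q\subset M$ is cp-compressible.

It is not compressible. Indeed, given $\Phi=\frac1n\sum_i\Ad(u_i)$, there are projections $q\ne0$ of arbitrarily small trace with $q\Phi(e_{11})q\ge q/2$. Let $y\in P=e_{11}Me_{11}$ be the supremum of the left supports of the elements $e_{11}u_i^*q$. Then $x=\mathrm{diag}(y,\sigma(y))$ satisfies $\tau(x)\le2n\tau(q)$, while $q\Phi(x)q\ge q/2$.
\end{example}

\section{Free independence through enlargement of filtrations}

A \emph{free Brownian motion} is a centered semicircular family $S=(S_t)_{0\le t\le1}$ with $\tau(S_rS_t)=\min(r,t)$. Its increments over disjoint intervals are free, and $W^*(S)\simeq L\FF_\infty$. Given a partition $t_0<\dots<t_p$, we write $\delta_j=t_j-t_{j-1}$ and $\Delta_jS=S_{t_j}-S_{t_{j-1}}$, so that $\|\Delta_jS\|=2\delta_j^{1/2}$. A semicircular element is \emph{standard} if it has trace $0$ and variance $1$.

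We begin with a variant of the free L\'evy theorem of [BCG03] (see also Section 1.2 in [D14]). We include a proof, since our drift is only square integrable.

\begin{lemma}\label{levy}
Let $M=P*W^*(S)$, with $P$ tracial and $S$ a free Brownian motion. Let $(G_t)_{0\le t\le1}$ be an increasing family of W$^*$-subalgebras of $M$, and let $\beta\in L^2([0,1],L^2M)$ have self-adjoint values. Assume that $X_t=S_t-\int_0^t\beta_r\,dr$ satisfies $E_{G_r}(X_t)=X_r$ for all $r\le t$. Then $X$ is a free Brownian motion in $M$, free independent to $G_0$.
\end{lemma}

\begin{proof}
It suffices to show that $X_1$ is a standard semicircular element free from $G_0$. Indeed, the hypotheses pass to the rescaled increments on any interval $[r,t]$, so $X_t-X_r$ is then semicircular of variance $t-r$ and free from $G_r$.

\emph{Step 1.} For $y,y'\in M$ and partitions of an interval $I$ with mesh tending to $0$, we have
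\begin{equation}\label{qv}
\sum_j\tau(y'\,\Delta_jS\,y\,\Delta_jS)\longrightarrow|I|\,\tau(y')\tau(y).
\end{equation}
The sum is bounded by $4\|y\|_2\|y'\|_2$, so we may assume that $y,y'$ are words in $P$ and the $S_t$. Expand the $j$-th term over the non-crossing pairings of its semicircular letters. The pairings that join the two letters $\Delta_jS$ contribute $\delta_j\tau(y')\tau(y)$. The others contribute $O(\delta_j^2)$, because $|\tau(S_t\Delta_jS)|\le\delta_j$. This proves \eqref{qv}.

\emph{Step 2.} Fix $n$, let $T=\id\otimes\tau:\MM_n(M)\to\MM_n$, and identify $X_t$ with $1\otimes X_t$. Take $z\in\MM_n(G_0)$ with $\im z\ge2$, and put
$$
g=T(z^{-1}),\qquad R_t=(z+tg-X_t)^{-1}.
$$
We have $\|g\|\le1/2$, and $X_t$ is a self-adjoint operator affiliated with $G_t$. So $R_t$ is a contraction in $\MM_n(G_t)$. We claim that $T(R_t)=g$ for all $t$.

Consider a partition of $[0,t]$ and put $\gamma_j=\delta_j+\|\Delta_jX-\Delta_jS\|_2$. Then $\sum_j\gamma_j=O(1)$ and $\gamma_j=O(\delta_j^{1/2})$, with constants independent of the partition. Write $R=R_{t_{j-1}}$ and $R'=R_{t_j}$. In the algebra of affiliated operators we have $R'-R=R(\Delta_jX-\delta_jg)R'$, whence
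$$
\|R'-R\|_2=O(\delta_j^{1/2}),\qquad\|R'-R-R\,\Delta_jS\,R'\|_2\le\gamma_j .
$$
Inserting these estimates in $R'-R=R\,\Delta_jX\,R+R\,\Delta_jX\,(R'-R)-\delta_jRgR'$, we get
$$
R'-R=R\,\Delta_jX\,R+R\,\Delta_jS\,R\,\Delta_jS\,R-\delta_jRgR+\rho_j,\qquad\|\rho_j\|_1=O(\gamma_j\delta_j^{1/2}).
$$
Apply $T$, sum over $j$, and pass to the limit along the dyadic partitions of $[0,t]$. The first term contributes $0$ by the martingale property, and $\sum_j\|\rho_j\|_1\to0$. For the second term, note that $r\mapsto R_r$ is $\|\ \|_2$-continuous and $\sum_j\|\Delta_jS\|^2\le4$. So up to an arbitrarily small error, uniform in the partition, we may replace $R_r$ by a fixed dyadic step function and apply \eqref{qv} entrywise. We obtain
$$
T(R_t)-g=\int_0^tT\big(R_r(T(R_r)-g)R_r\big)\,dr,
$$
and Gronwall's inequality proves the claim.

\emph{Step 3.} Let $s$ be a standard semicircular element free from $G_0$, in some larger algebra. Step 2 applies equally to a free Brownian motion free from $G_0$. Hence
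\begin{equation}\label{res}
T((w-X_1)^{-1})=T((w-s)^{-1})
\end{equation}
whenever $w=z+T(z^{-1})$ with $\im z\ge2$. Every $w\in\MM_n(G_0)$ with $\im w\ge3$ has this form, since $z\mapsto w-T(z^{-1})$ is a strict contraction of $\{\im z\ge2\}$ into itself.

Scalar values of $w$ show that $X_1$ has the semicircle law, so it is bounded and $\|X_1\|=2$. As functions of $c=w^{-1}$, the two sides of \eqref{res} are $T(c(1-X_1c)^{-1})$ and $T(c(1-sc)^{-1})$. These are holomorphic on the ball $\|c\|<1/2$ of $\MM_n(G_0)$ and agree on a non-empty open subset. Therefore $T(c(X_1c)^k)=T(c(sc)^k)$ for all $c$ and $k$. Taking $n=k+2$ and $c=\sum_{i=0}^ke_{i,i+1}\otimes a_i$ with $a_i\in G_0$ gives
$$
\tau(a_0X_1a_1\cdots X_1a_k)=\tau(a_0sa_1\cdots sa_k).
$$
So $X_1$ is free from $G_0$.
\end{proof}

A separable tracial W$^*$-algebra is \emph{Connes embeddable} if it has a trace preserving embedding into an ultrapower of the hyperfinite II$_1$ factor. This property is stable under free products [V98]. We let $\mu_n$ be the Gaussian probability measure on $m$-tuples of Hermitian $n\times n$ matrices with density proportional to $e^{-H}$, where $H(x)=\frac{n^2}2\sum_i\tr(x_i^2)$ and $\tr$ is the normalized trace.

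We use Voiculescu's asymptotic freeness theorem in the following form (see 5.4.5 in [AGZ10]). If uniformly bounded deterministic Hermitian tuples $A^{(n)}$ converge in moments to $a$, then $\int\tr f(A^{(n)},x)\,d\mu_n(x)\to\tau(f(a,s))$ for every polynomial $f$, where $s$ is a standard free semicircular $m$-tuple free from $a$.

A \emph{shear over $P$} is an operation on self-adjoint tuples that adds to one coordinate a self-adjoint polynomial in the other coordinates, with coefficients in $P$.

\begin{lemma}\label{shear}
Let $P$ be Connes embeddable, and let $s=(s_1,\dots,s_m)$ be a standard free semicircular family, free from $P$. If $s'$ is obtained from $s$ by finitely many successive shears over $P$, then $\sum_i\|s_i'\|_2^2\ge m$.
\end{lemma}

\begin{proof}
Express the shears by formal self-adjoint polynomials in the coordinates and in a finite self-adjoint tuple $a$ from $P$. Choose uniformly bounded Hermitian tuples $A^{(n)}$ converging in moments to $a$. With $A^{(n)}$ in place of $a$, each shear is a bijection of the space of Hermitian $m$-tuples that preserves Lebesgue measure. So is their composition $F_n$. Thus $\int e^{H-H\circ F_n}d\mu_n=1$, and Jensen's inequality gives $\int H\circ F_n\,d\mu_n\ge\int H\,d\mu_n$. Divide by $n^2/2$ and let $n\to\infty$.
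\end{proof}

\begin{theorem}\label{drift}
Let $M=P*W^*(S)*W^*(z_1,z_2,\dots)$, where $P$ is Connes embeddable, $S$ is a free Brownian motion and $(z_k)_k$ is a standard free semicircular family. Put $M_k=P\vee W^*(S,z_1,\dots,z_k)$. Let $h_k=h_k^*\in M_{k-1}$, $k\ge1$, satisfy $K:=\sum_k\|h_k\|_2^2<\infty$. Then $M$ contains a free Brownian motion that is free independent to
$$
G=P\vee W^*(z_k+h_k\mid k\ge1).
$$
\end{theorem}

\begin{proof}
Put $y_k=z_k+h_k$ and $G_t=G\vee W^*(S_r\mid r\le t)$. Let $\mathcal E\subset L^2([0,1],L^2M)$ be the real subspace of step functions $b=\sum_{j=1}^pb_j1_{(t_{j-1},t_j]}$ with $b_j=b_j^*\in G_{t_{j-1}}$. Define a real linear functional on $\mathcal E$ by $\ell(b)=\sum_j\tau(b_j\Delta_jS)$. We claim that
\begin{equation}\label{energy}
2\ell(b)-\sum_j\delta_j\|b_j\|_2^2\le K,\qquad\forall b\in\mathcal E .
\end{equation}

By $\|\ \|_2$-density, we may assume that each $b_j$ is a self-adjoint polynomial over $P$ in $y_1,\dots,y_m$ and finitely many $S_r$ with $r\le t_{j-1}$. We keep these polynomials fixed and prove the inequality with right hand side $\sum_{k\le m}\|h_k\|_2^2$. Both sides are $\|\ \|_2$-continuous in $h_1,\dots,h_m$ on bounded sets. So by Kaplansky's density theorem we may assume that each $h_k$, $k\le m$, is a self-adjoint polynomial over $P$ in $z_1,\dots,z_{k-1}$ and finitely many $S_r$. Refining the partition does not change the left hand side, so we may also assume that it contains all the times $r$ that occur.

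Let $s_j=\delta_j^{-1/2}\Delta_jS$ and start from the tuple $(s_1,\dots,s_p,z_1,\dots,z_m)$. First replace $z_k$ by $y_k$, in the order $k=m,\dots,1$. Then replace $s_j$ by $s_j-\delta_j^{1/2}b_j$, in the order $j=p,\dots,1$. In this order, every step is a shear over $P$. Since $\tau(z_kh_k)=0$, Lemma \ref{shear} gives
$$
\sum_{k=1}^m\big(1+\|h_k\|_2^2\big)+\sum_{j=1}^p\big(1-2\tau(b_j\Delta_jS)+\delta_j\|b_j\|_2^2\big)\ge m+p,
$$
which proves \eqref{energy}.

Applying \eqref{energy} to real multiples of $b$ shows that $\ell$ has norm at most $K^{1/2}$. So there is $\beta$ in the closure of $\mathcal E$ with $\ell(b)=\int_0^1\tau(b(r)\beta_r)\,dr$ for all $b\in\mathcal E$. The integral over $[0,t]$ of an element of $\mathcal E$ lies in $G_t$, hence $X_t=S_t-\int_0^t\beta_r\,dr$ lies in $L^2G_t$. Testing on $b=a1_{(r,t]}$ with $a=a^*\in G_r$ gives $\tau(a(X_t-X_r))=0$. Thus $E_{G_r}(X_t)=X_r$, and Lemma \ref{levy} applies with $G_0=G$.
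\end{proof}

\section{AFD subalgebras of free products}

We now place a conjugate of a given AFD algebra inside an algebra $G$ as in Theorem \ref{drift}. The point is that averaging over a large finite dimensional algebra $B$ almost kills free noise. So an element commuting with $B$ can be recovered, up to a small error, from a very faint observation of it.

Precisely, put $m(B)=\int_{\cU(B)}|\tau(u)|^2du$. If $z$ is a standard semicircular element free from $B$, then
\begin{equation*}
\|E_{B'\cap M}(z)\|_2^2=\int_{\cU(B)}\tau(uzu^*z)\,du=m(B).\tag{$*$}
\end{equation*}
If finite dimensional algebras $B_j$ increase to a diffuse algebra $N$, then $m(B_j)\to0$. Indeed, $m(B_j)^{1/2}$ is the length of the projection of $\hat1\otimes\hat1$ onto the $B_j$-central vectors of $L^2N\vt L^2N$, and this bimodule has no non-zero $N$-central vector.

\begin{theorem}\label{main}
Let $M=P*L\FF_\infty$, with $P$ separable and Connes embeddable. Let $N_1,\dots,N_r\subset M$ be AFD subalgebras, $F\subset M$ a finite set and $\eps>0$. Then there exist a W$^*$-algebra $P\subset G\subset M$ and unitaries $u_1,\dots,u_r\in M$ such that:

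$1^\circ$ $\|u_i-1\|_2\le\eps$ and $u_iN_iu_i^*\subset G$ for all $i$;

$2^\circ$ $\|y-E_G(y)\|_2\le\eps$ for all $y\in F$;

$3^\circ$ $M$ contains a free Brownian motion that is free independent to $G$.
\end{theorem}

\begin{proof}
We treat one algebra $N$ first. Adjoining a MASA of $N'\cap M$ to $N$ gives an AFD algebra that contains its relative commutant, and is therefore diffuse. So we may assume $N$ diffuse. Put $\eps_j=2^{-j-2}\eps$. Choose finite dimensional algebras $\mathbb C=B_0\subset B_1\subset\cdots$ generating $N$, with $2^jm(B_j)^{1/2}\le\eps_j$ for $j\ge1$.

Let $P_l=P*L\FF_l\subset M$, and fix a trace preserving embedding $\iota:N\to P_2$. As $M$ is a II$_1$ factor, there are unitaries $w_j\in M$, with $w_0=1$, such that $w_j\iota(b)w_j^*=b$ for $b\in B_j$. Then $v_j=w_j^*w_{j+1}$ commutes with $\iota(B_j)$. Write $v_j=e^{ia_j}$, where $a_j=a_j^*\in\iota(B_j)'\cap M$ and $\|a_j\|\le\pi$.

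Take $l\ge2$ so large that $E_{P_l}$ moves $a_0$ and the elements of $F$ by at most $\eps_0$ in $\|\ \|_2$. The remaining free generators give a decomposition
$$
M=P_l*W^*(S)*W^*(z_1,z_2,\dots)
$$
as in Theorem \ref{drift}, with $M_k\nearrow M$. Choose distinct indices $k(j)$, $j\ge1$, such that $\|a_j-E_{M_{k(j)-1}}(a_j)\|_2\le\eps_j$. Define
$$
h_{k(j)}=2^{-j}E_{M_{k(j)-1}}(a_j),
$$
and put $h_k=0$ for all other $k$. Then $\sum_k\|h_k\|_2^2\le\pi^2/3$. So $G=P_l\vee W^*(z_k+h_k\mid k\ge1)$ satisfies $3^\circ$ by Theorem \ref{drift}. It satisfies $2^\circ$ by the choice of $l$.

For $1^\circ$, put $a_0'=E_{P_l}(a_0)$ and
$$
a_j'=2^jE_{\iota(B_j)'\cap M}\big(z_{k(j)}+h_{k(j)}\big),\qquad j\ge1 .
$$
This expectation is an average over unitaries of $\iota(B_j)\subset G$, so $a_j'\in G$. By $(*)$, we have $\|a_j'-a_j\|_2\le\eps_j+2^jm(B_j)^{1/2}\le2\eps_j$ for $j\ge1$. Hence the unitaries $v_j'=e^{ia_j'}\in G$ satisfy $\|v_j'-v_j\|_2\le2\eps_j$ for all $j\ge0$.

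Let $w_j'=v_0'\cdots v_{j-1}'\in G$ and $U_j=w_j'w_j^*$. Then $U_0=1$ and $\|U_{j+1}-U_j\|_2=\|v_j'-v_j\|_2$. So $U_j$ converges in $\|\ \|_2$ to a unitary $u$ with $\|u-1\|_2\le\eps$. If $b\in B_i$ and $j\ge i$, then $U_jbU_j^*=w_j'\iota(b)w_j'^*\in G$. Passing to the limit gives $uNu^*\subset G$.

For several algebras, take one $l$ that works for all of them and use disjoint sets of indices $k(j)$. Then $\sum_k\|h_k\|_2^2\le r\pi^2/3$, and the rest is unchanged.
\end{proof}

We need the following two recent results.

(I) $L\FF_t\simeq L\FF_\infty$ for all $1<t\le\infty$ ([O26]; see also [Sh26b]).

(II) If $Q,Q_0$ are diffuse separable tracial W$^*$-algebras, there is a unitary $U\in Q*Q_0*L\FF_\infty$ such that $Q$ and $UQ_0U^*$ are free and generate $Q*Q_0*L\FF_\infty$. This is the free absorption theorem of (Section 5 in [Sh26b]), applied to separable weakly dense C$^*$-subalgebras of $Q,Q_0$ that contain Haar unitaries.

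\begin{proof}[Proof of Theorems {\rm\ref{B}} and {\rm\ref{C}.}$1^\circ$]
In the setting of \ref{B}, (II) identifies $Q\subset M$ with $Q\subset P*L\FF_\infty$, where $P=Q*Q_0$. Apply Theorem \ref{main} with $N_1=N$, and let $X$ be the resulting free Brownian motion. If $v\in W^*(X)$ is a Haar unitary, then $vGv^*$ is free from $G$. As $Q\subset G$, the unitary $u=vu_1$ works. The diffuse algebra $u^*Qu$ is then free from $N$, so $N$ is compressible by (1.4 in [P25]).

In the setting of \ref{C}, we may assume $M=L\FF_\infty$ by (I). Apply Theorem \ref{main} with $P=\mathbb C$, $N_1=N$, $N_2=Q$, and take $v$ as before. Each of the algebras $u_2^*W^*(X)u_2\simeq L\FF_\infty$ and $(u_2^*vu_1)N(u_2^*vu_1)^*$ is free from $Q$.
\end{proof}

For \ref{C}.$2^\circ$, we recall Hayes' $1$-bounded entropy $h(D:G)$ of a diffuse subalgebra $D$ in the presence of a separable tracial algebra $G$ ([H18]; see also the appendix to [HJK25]). Take a countable self-adjoint generating family of $G$ that includes one of $D$, and fix for each generator a bound larger than its norm. Given a neighborhood $\mathcal O$ of the law of this family, let $\Gamma_n(\mathcal O)$ be the set of \emph{microstates}, that is, families of Hermitian $n\times n$ matrices with these norm bounds and with law in $\mathcal O$. For a finite set $F$ of generators of $D$, let $K_n(F,\eps,\mathcal O)$ be the least number of families needed to approximate every microstate, up to unitary conjugation, within $\eps$ in $\|\ \|_2$ on the coordinates in $F$. Then
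$$
h(D:G)=\sup_{F,\eps}\ \inf_{\mathcal O}\ \limsup_n\ n^{-2}\log K_n(F,\eps,\mathcal O).
$$
This does not depend on the choices made, and it can only decrease when $G$ is enlarged. The solution of the Peterson--Thom conjecture ([H22], [BeC22], [BoC23]; see Section 2.3 in [HJK25]) gives:

(III) A diffuse subalgebra $D\subset L\FF_\infty$ with $h(D:L\FF_\infty)\le0$ is amenable.

\begin{lemma}\label{germ}
Let $Q\subset G$ be separable tracial W$^*$-algebras, with $Q$ diffuse and AFD. Let $y=y^*\in G$ and let $X$ be a free Brownian motion free from $G$. Put
$$
D_t=Q\vee W^*(X_r+ry\mid r\le t),\qquad D=\bigcap_{t>0}D_t .
$$
Then $D\subset G$, and $h(Q\vee W^*(w):G)\le0$ for every $w=w^*\in D$.
\end{lemma}

\begin{proof}
In the Fock decomposition $L^2(G*W^*(X))=\bigoplus_{k\ge0}(L^2G)^{\otimes(k+1)}\otimes L^2([0,1]^k)$, the subalgebra $G\vee W^*(X_r\mid r\le t)$ corresponds to the kernels supported in $[0,t]^k$. These subspaces decrease to $L^2G$ as $t\to0$, so $D\subset G$.

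Take generators of $G$ that include $w$, $y$ and a generating sequence $q_1,q_2,\dots$ of $Q$. Let $C$ be the norm bound for $y$. Fix $\eps>0$, $0<t\le1$ and $q=(q_1,\dots,q_m)$. Since $w\in D_t$, after enlarging $m$ we can find a partition of $[0,t]$ and a polynomial $f$ such that
$$
\|f(q,s+\lambda y)-w\|_2<\eps,\qquad\text{where }s=(\delta_j^{-1/2}\Delta_jX)_j,\quad\lambda=(\delta_j^{1/2})_j .
$$
Write $(B,W,Y)$ for the coordinates of a microstate that correspond to $(q,w,y)$. There exist $0<\eta<\eps$, $\mathcal O$ and $n_0$ such that
\begin{equation}\label{decode}
\mu_n\big\{Z\ \big|\ \|f(B^0,Z+\lambda Y)-W\|_2<2\eps\big\}\ge1/2
\end{equation}
whenever $n\ge n_0$, $(B,W,Y)$ comes from $\Gamma_n(\mathcal O)$, and $B^0$ is a Hermitian tuple with the same norm bounds as $B$ and $\max_i\|B_i-B_i^0\|_2<\eta$. Otherwise there would be a sequence of counterexamples with $n\to\infty$ and $(B^0,W,Y)$ converging in moments to $(q,w,y)$. This contradicts asymptotic freeness and Markov's inequality.

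Since $Q$ is AFD, we can shrink $\mathcal O$ and increase $n_0$ so that the $B$-coordinates of any two microstates are unitarily conjugate up to $\eta$ [J03]. Fix $n\ge n_0$ with $\Gamma_n(\mathcal O)\ne\emptyset$, and let $B^0$ come from one microstate. Among the microstates whose $B$-coordinates are within $\eta$ of $B^0$, take a maximal family $(B^\alpha,W^\alpha,Y^\alpha)_\alpha$ with $\|W^\alpha-W^{\alpha'}\|_2\ge4\eps$ for $\alpha\ne\alpha'$. Its size is at least $K_n(F,4\eps,\mathcal O)$, where $F=\{q_1,\dots,q_m,w\}$.

The sets $\Omega_\alpha=\{Z\mid\|f(B^0,Z)-W^\alpha\|_2<2\eps\}$ are disjoint. Let $\rho_\alpha$ be the density, with respect to $\mu_n$, of the translate of $\mu_n$ by $\lambda Y^\alpha$. A Gaussian integral gives $\int\rho_\alpha^2\,d\mu_n=\exp(n^2t\|Y^\alpha\|_2^2)$. By \eqref{decode} and Cauchy--Schwarz,
$$
\frac14\le\Big(\int_{\Omega_\alpha}\rho_\alpha\,d\mu_n\Big)^2\le\mu_n(\Omega_\alpha)\,e^{n^2tC^2}.
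$$
Summing over $\alpha$ gives $K_n(F,4\eps,\mathcal O)\le4e^{n^2tC^2}$. As $t$, $\eps$ and the initial $m$ were arbitrary, the entropy is at most $0$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{C}.}$2^\circ$]
By (I), we may assume $M=L\FF_\infty$. Being maximal amenable, $Q$ is diffuse. Let $\mathcal V$ be the weakly closed span of $F_0(Q)$, so that $\mathcal V\subset M\ominus Q$. In a diffuse abelian algebra, the self-adjoint unitaries of trace $0$ span a weakly dense subspace of $\ker\tau$. Hence $\mathcal V$ contains every centered semicircular element of $M$ that is free from $Q$.

Apply Theorem \ref{main} with $N_1=Q$, and conjugate by $u_1^*$. This gives algebras $G\supset Q$, each free from some free Brownian motion $X$ in $M$, such that $E_G$ approximates the identity in $\|\ \|_2$ on any prescribed finite set. So it suffices to show that $y-E_Q(y)\in\mathcal V$ when $y=y^*$ lies in such an algebra $G$.

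With $D_t$ and $D$ as in Lemma \ref{germ}, consider the analogue of the innovation process of classical filtering theory [FKK72],
$$
X_t'=X_t+\int_0^t\big(y-E_{D_r}(y)\big)\,dr=(X_t+ty)-\int_0^tE_{D_r}(y)\,dr\in D_t .
$$
For $r\le t$, the increment $X_t-X_r$ is free from $D_r$, and $E_{D_r}(y-E_{D_{r'}}(y))=0$ for $r'\ge r$. Thus $E_{D_r}(X_t')=X_r'$. By Lemma \ref{levy}, applied in $G*W^*(X)$, the process $X'$ is a free Brownian motion free from $D_0=Q$. Therefore
$$
y-\frac1t\int_0^tE_{D_r}(y)\,dr=\frac1t(X_t'-X_t)\in\mathcal V .
$$
As $t\to0$, these elements stay bounded and converge in $\|\ \|_2$ to $y-w$, where $w=E_D(y)$. By Lemma \ref{germ} and (III), the algebra $Q\vee W^*(w)$ is amenable. By maximality $w\in Q$, so $w=E_Q(y)$ and $y-E_Q(y)\in\mathcal V$.
\end{proof}

\section{Further remarks and problems}

\noindent{\bf 4.1. Ergodic inclusions.} Let $Q\subset M$ be a cp-compressible inclusion of II$_1$ factors, and put $\mathcal M=M\vt\cB(\ell^2\mathbb N)$ and $\mathcal M_1=\langle M,e_Q\rangle\vt\cB(\ell^2\mathbb N)$. If $\cN\subset\mathcal M$ is AFD, then $\cN'\cap\mathcal M_1$ is the endomorphism algebra of the bimodule in \ref{A}$(c)$. By the proof of Proposition \ref{forward}, it has a non-zero properly infinite direct summand. In particular $\cN'\cap\mathcal M_1\ne\mathcal Z(\cN)$, so $\mathcal M\subset\mathcal M_1$ is not AFD-ergodic (compare Theorem 0.2 in [P25]). By Theorem \ref{C}, this applies to every irreducible hyperfinite subfactor $Q$ of a free group factor. Without the stabilization, the failure of AFD-ergodicity in that case is due to Ge and Popa [GP98].

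\medskip
\noindent{\bf 4.2. The free complementation problem.} We have not decided whether every maximal amenable subalgebra of a free group factor is freely complemented. In the proof of Theorem \ref{drift}, the drift is a function of $G$ and of the past of $S$. We do not know how to recover $S$ from $G$ and $X$, so we have no control on the algebra that they generate.

\medskip
\noindent{\bf 4.3. Beyond embeddable free products.} Connes embeddability enters the proof of Theorem \ref{B} only through Lemma \ref{shear}. We do not know whether it can be removed from the lemma or from the theorem. We also do not know whether the conclusion of Theorem \ref{B} holds for every compressible subalgebra $Q$ of an arbitrary II$_1$ factor. A positive answer would show that compressibility is equivalent to the existence of a diffuse subalgebra free from $Q$, a question left open in (1.8 in [P25]).

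\end{document}
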